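\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\F{\mathcal{F}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\newcommand{\pf}{\noindent\textbf{Proof: }}
\newcommand{\pfof}[1]{\noindent\textbf{Proof of #1: }}
\newcommand{\eop}{\hfill$\Box$\medskip}
\allowdisplaybreaks

\begin{document}
\title{\Large\bf Law of the logarithm for internal diffusion limited aggregation\\ in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A(n)$ be the internal DLA cluster of $n$ particles on $\Z^d$, $d\ge3$, and let $r_n$ be the radius of the ball of volume $n$. The inner and outer errors of $A(n)$ with respect to this ball are known to be $O(\sqrt{\log r_n})$. We find the exact asymptotics of both. The inner error, divided by $\sqrt{\log r_n}$, converges in probability to $\sqrt{(d-1)g/d}$, where $g$ is the Green function of simple random walk at the origin. Almost surely this constant is also its lower limit, while its upper limit is $\sqrt g$. For the outer error the corresponding constants are $\sqrt{(d-1)/\kappa}$ and $\sqrt{d/\kappa}$, where $\kappa$ is given by a deterministic variational problem. It follows that almost surely the outer error exceeds the inner error for all large $n$.
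\end{abstract}

\section{Introduction}

Let $S^1,S^2,\dots$ be independent simple random walks on $\Z^d$ started at the origin. Put $A(0):=\emptyset$ and, for $k\ge1$,
\[
\sigma_k:=\inf\{j\ge0:S^k_j\notin A(k-1)\},\qquad X_k:=S^k_{\sigma_k},\qquad A(k):=A(k-1)\cup\{X_k\}.
\]
This growth process is internal diffusion limited aggregation (internal DLA). It was introduced by Meakin and Deutch \cite{MD}, who asked how smooth the resulting surface is, and by Diaconis and Fulton \cite{DF}. Let $\omega_d$ be the volume of the Euclidean unit ball and $r_n:=(n/\omega_d)^{1/d}$. The inner and outer errors are
\[
\delta_I(n):=r_n-\min\{|x|:x\in\Z^d\setminus A(n)\},\qquad \delta_O(n):=\max\{|x|:x\in A(n)\}-r_n .
\]

Lawler, Bramson and Griffeath \cite{LBG} proved that both errors are $o(r_n)$. Lawler \cite{La} improved this to $r_n^{1/3}$ up to logarithmic factors. Bounds of logarithmic size were obtained independently by Asselah and Gaudilli\`ere \cite{AG1,AG2} and by Jerison, Levine and Sheffield \cite{JLS1,JLS2}. In this paper $d\ge3$, and in this case their result reads as follows.

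\begin{thrm}[\cite{AG2,JLS2}]\label{known}
There is a constant $\beta_d<\infty$ such that almost surely
\[
\limsup_{n\to\infty}\frac{\max\{\delta_I(n),\delta_O(n)\}}{\sqrt{\log r_n}}\le\beta_d .
\]
\end{thrm}

Asselah and Gaudilli\`ere \cite{AG3} then showed that errors of order $\sqrt{\log r_n}$ occur infinitely often. Their constants do not match those of Theorem \ref{known}. Fluctuations averaged over the boundary are understood much more precisely. Jerison, Levine and Sheffield \cite{JLS3} proved a central limit theorem whose limit is a variant of the Gaussian free field. For recent results on Gaussian fluctuations and on upper bounds for the maximal error on cylinders, see \cite{BSY}.

These works leave open whether $\delta_I(n)/\sqrt{\log r_n}$ and $\delta_O(n)/\sqrt{\log r_n}$ converge in any sense, and what the best constant in Theorem \ref{known} is. We answer both questions in every dimension $d\ge3$.

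\section{Main results}

Under $\P_x$, let $S$ be a simple random walk started at $x$. Let $G(x)$ be the expected number of visits of $S$ to $x$ under $\P_0$, time $0$ included, and put $g:=G(0)$. We begin with the inner error.

\begin{thrm}\label{inner}
As $n\to\infty$, $\delta_I(n)/\sqrt{\log r_n}\to\sqrt{(d-1)g/d}$ in probability. Moreover, almost surely,
\[
\liminf_{n\to\infty}\frac{\delta_I(n)}{\sqrt{\log r_n}}=\sqrt{\frac{(d-1)g}{d}},\qquad
\limsup_{n\to\infty}\frac{\delta_I(n)}{\sqrt{\log r_n}}=\sqrt g .
\]
\end{thrm}

The outer error is governed by a different constant. For a finite set $T\subset\Z^d$ and $x,y\in T$, define
\[
F_T(x,y):=\P_x(S\mbox{ visits }y\mbox{ before leaving }T),\qquad D_T(x,y):=-\log F_T(x,y),
\]
so that $D_T(x,x)=0$. Connectedness always refers to nearest neighbours. For finite connected $T\ni0$ and $h>0$, put
\begin{equation}\label{energy}
\cE(T):=\sum_{x\in T}D_T(0,x),\qquad \cE_*(h):=\inf\Big\{\cE(T):\ \max_{x\in T}|x|\ge h\Big\}.
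\end{equation}

\begin{thrm}\label{outer}
The limit $\kappa:=\lim_{h\to\infty}h^{-2}\cE_*(h)$ exists, and $0<\kappa\le\frac12\operatorname{arccosh}d$. As $n\to\infty$, $\delta_O(n)/\sqrt{\log r_n}\to\sqrt{(d-1)/\kappa}$ in probability. Moreover, almost surely,
\[
\liminf_{n\to\infty}\frac{\delta_O(n)}{\sqrt{\log r_n}}=\sqrt{\frac{d-1}{\kappa}},\qquad
\limsup_{n\to\infty}\frac{\delta_O(n)}{\sqrt{\log r_n}}=\sqrt{\frac d\kappa}.
\]
\end{thrm}

\begin{cor}\label{asym}
Almost surely, the following hold.

$(1)$ For each of the two normalized errors, the set of limit points is the whole interval between its lower and upper limits.

$(2)$ $\delta_O(n)>\delta_I(n)$ for all large $n$. The best constant in Theorem \ref{known} is therefore $\sqrt{d/\kappa}$.
\end{cor}

\begin{remark}
The Gaussian limit in \cite{JLS3} is symmetric under a change of sign. By Corollary \ref{asym}, the extremes are not. The proofs show that both errors are produced at the scale of the lattice: the inner error by single sites which all walks miss, and the outer error by thin tentacles. We do not have a closed formula for $\kappa$.
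\end{remark}

The closest earlier works are \cite{AG2,AG3,JLS2}. In \cite{AG3}, a site at depth $h$ is shown to be vacant with probability at most $e^{-ch^2}$, for an unspecified $c>0$. The same paper produces holes by a comparison with independent walks, and tentacles by stopping particles on a sphere and releasing them afterwards. We use both ideas. The sharp constants need two further ingredients. The first is that, apart from a sparse set, the front is within $o(\sqrt{\log r_n})$ of the sphere (Proposition \ref{sparse}). The second is that the cost of a tentacle is the energy \eqref{energy}, and that this energy scales quadratically under a replication procedure (Lemma \ref{replicate}).

Several tools are taken from the literature. Martingales built from harmonic functions are central to \cite{JLS1,JLS2}, and Lemma \ref{holes} is a multiplicative form of the counting argument in \cite{LBG,AG1}. The function $q$ in the proof of Lemma \ref{rw} comes from \cite{LP}, and a mean value estimate like Lemma \ref{rw}(3) appears in \cite{AG1}. A crossing estimate of the type of Lemma \ref{cross} is used in \cite{AG2}. The function $D_T$ is a killed version of the hitting distance of \cite{BB}.

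The last step of our lower bound for the upper limit in Theorem \ref{outer} follows the proof by Hou, Ren and Song \cite{HRS} of the law of iterated logarithm for branching Markov processes, which builds on \cite{As}. They write a fluctuation as a sum of conditionally independent contributions, identify its conditional tail up to summable errors, and apply the conditional Borel--Cantelli lemma along a discrete set of times. Here the abelian property and the strong Markov property play a role similar to that of the branching property. The tails are still of the form $e^{-\alpha h^2}$, but $\alpha$ comes from a large deviation computation, which replaces the Berry--Esseen inequality.

Section \ref{s3} contains facts on random walks, the abelian property and the Borel--Cantelli lemma. Subsection \ref{s41} gives the estimates needed for both errors. Theorem \ref{inner} is proved in Subsection \ref{s42}. Theorem \ref{outer} and Corollary \ref{asym} are proved in Section \ref{s5}.

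\section{Preliminary}\label{s3}

We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$. The positive constants $c,C$ may change from line to line and depend only on $d$ and on parameters that have been fixed. Let $\F_n:=\sigma(S^1,\dots,S^n)$. Put $B(x,r):=\{y\in\Z^d:|y-x|<r\}$ and $B_r:=B(0,r)$, and let $\partial B_r$ be the set of sites outside $B_r$ with a neighbour in $B_r$. The exit time of a walk from $B_r$ is $\tau_r$. The Green function of the walk killed at $\tau_r$ is $G_r(x,y)$; it is symmetric. The discrete Laplacian is $\Delta f(x):=\E_xf(S_1)-f(x)$.

By \cite[Theorem 4.3.1]{LL},
\begin{equation}\label{green}
G(x)=\frac{2}{(d-2)\omega_d}|x|^{2-d}+O(|x|^{-d}),\qquad x\ne0.
\end{equation}
Also $G(x)\le g-1$ for $x\ne0$, since $G=g-1$ at the neighbours of the origin. A shell $\{t\le|w|<t+1\}$ has $O(L^{d-1})$ sites in any ball of radius $L\ge1$. Hence, uniformly in $t$ and $y$,
\begin{equation}\label{shell}
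\sum_{w:\ t\le|w|<t+1,\ |w-y|\ge L}|w-y|^{-d}\lesssim L^{-1},\qquad L\ge1.
\end{equation}

\begin{lemma}\label{rw}
Let $r$ be large.

$(1)$ For distinct $x,y\in B_r$, we have $G_r(x,y)\lesssim(r+1-|x|)(r+1-|y|)|x-y|^{-d}$.

$(2)$ Put $u_r(x):=\omega_dr^dG_r(0,x)-\sum_{y}G_r(y,x)$. If $0<r-|x|\le r^{1/3}$, then
\[
G_r(0,x)=\frac{2(r-|x|)+O(1)}{\omega_dr^{d-1}},\qquad u_r(x)=d(r-|x|)^2+O(1).
\]

$(3)$ If $\Delta f=0$ on $B_r$, then $\big|\sum_{B_r}f-\omega_dr^df(0)\big|\lesssim\sum_{\partial B_r}|f|$.
\end{lemma}
\pf (1) Let $v$ be a unit vector with $x\cdot v=|x|$. The martingale $N_j:=r+1-S_j\cdot v$ is non-negative up to time $\tau_r$, and $|S_j-x|^2-d(N_j-N_0)^2$ is also a martingale under $\P_x$. Let $\sigma$ be the exit time from $B_r\cap B(x,L)$. Then
\[
L^2\,\P_x(|S_\sigma-x|\ge L)\le d\,\E_xN_\sigma^2\le d(N_0+L+1)N_0 .
\]
Thus $\P_x(|S_\sigma-x|\ge L)\lesssim(r+1-|x|)/L$, the case $L<N_0$ being trivial. If $|x-y|\ge8$, take $L=|x-y|/4$. Apply this bound and the strong Markov property first at $x$ and then, by symmetry, at $y$. What remains is the Green function between two sites at distance at least $L$, which is $O(L^{2-d})$. If $|x-y|<8$, use $G_r\le g$.

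(2) The first formula follows from \eqref{green} and $G_r(0,x)=G(x)-\E_xG(S_{\tau_r})$. For the second, let
\[
q(x):=|x|^2+\omega_dr^dG(x)-\frac{d}{d-2}r^2 .
\]
By \eqref{green} and Taylor's formula, $q(x)=d(r-|x|)^2+O(1)$ when $|r-|x||\le r^{1/3}$. On $B_r$ we have $\Delta q=\Delta u_r=1-\omega_dr^d1_{\{0\}}$. On $\partial B_r$ we have $u_r=0$ and $q=O(1)$. The maximum principle gives $u_r-q=O(1)$ on $B_r$.

(3) Summation by parts gives $\sum f\Delta u_r=\sum u_r\Delta f=0$. That is,
$\sum_{B_r}f-\omega_dr^df(0)=-\sum_{\partial B_r}f\Delta u_r$. By (2), $\Delta u_r=O(1)$ on $\partial B_r$.
\eop

\begin{lemma}\label{cross}
Let $V\subset\Z^d$ have at most $v$ sites, where $v\ge1$. Then for all $x$ and $L>0$,
\[
\P_x\big(S_j\in V\mbox{ for all $j$ before the exit time from }B(x,L)\big)\le2\exp(-cLv^{-1/d}).
\]
\end{lemma}
\pf Since $\P_w(S_j=y)\lesssim j^{-d/2}$, there is $1\le j_0\lesssim v^{2/d}$ with $\P_w(S_{j_0}\in V)\le1/4$ for all $w$. Put $L_0:=2\sqrt{j_0}$. By Doob's inequality, the walk from $w$ exits $B(w,L_0)$ by time $j_0$ with probability at most $1/4$. So it stays in $V$ at all times before this exit with probability at most $1/2$. Apply this $\lfloor L/(L_0+1)\rfloor$ times.
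\eop

Next we recall the construction of Diaconis and Fulton \cite{DF}. Each site carries an infinite stack of independent instructions, each pointing to a uniformly chosen neighbour. Consider finitely many particles on $\Z^d$. A \emph{move} at an occupied site $x$ sends one particle from $x$ along the first unused instruction at $x$. The move is \emph{legal} if $x$ holds at least two particles. A configuration is \emph{stable} if no site holds more than one particle. If each move is chosen using only the instructions already seen, then the moving particles make fresh simple random walk steps.

\begin{lemma}\label{abel}
$(1)$ Almost surely, all maximal sequences of legal moves are finite and end with the same occupied set, called the stabilization. It contains every site which is occupied at some stage of a legal sequence.

$(2)$ Let $T=\{y_1,\dots,y_m\}$ have $m$ sites, and place $m$ particles at $x_1,\dots,x_m\in T$, with repetitions allowed. Their stabilization equals $T$ with probability at least $\prod_{i=1}^mF_T(x_i,y_i)$.
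\end{lemma}
\pf We use the least action principle (see \cite{FL}): if a finite sequence of moves, legal or not, ends in a stable configuration, then no legal sequence makes more moves than it at any site. Indeed, consider the first legal move which would exceed this bound, say at $x$. At that moment $x$ has sent as many particles as in the given sequence and has received at most as many. So $x$ holds at most one particle, a contradiction.

Moving surplus particles one at a time until they find vacant sites is a legal sequence which almost surely ends in a stable configuration. Hence all legal sequences are finite, and any two maximal ones make the same number of moves at each site. A legal move never empties a site. This proves (1).

For (2), move the first particle until it visits $y_1$ or leaves $T$, then the second until it visits $y_2$ or leaves $T$, and so on, without regard to legality. With probability $\prod_iF_T(x_i,y_i)$ all particles reach their targets. The resulting configuration is then stable, and every instruction used points into $T$. By the least action principle, the stabilization is contained in $T$. Since it has $m$ sites, it equals $T$.
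\eop

In particular, for $1\le n_0\le n$, the conditional law of $A(n)$ given $\F_{n_0}$ is that of the stabilization of one particle at each site of $A(n_0)$ together with $n-n_0$ further particles at the origin.

\begin{lemma}\label{bc}
Let $(\cH_k)_{k\ge0}$ be a filtration and $E_k\in\cH_k$. Put $\Lambda:=\sum_{k\ge1}\P(E_k|\cH_{k-1})$.

$(1)$ Up to a null set, $\{E_k\mbox{ infinitely often}\}=\{\Lambda=\infty\}$.

$(2)$ For $m\ge\mu>0$, we have $\P\big(\sum_k1_{E_k}\ge m,\ \Lambda\le\mu\big)\le(e\mu/m)^m$.
\end{lemma}
\pf Part (1) is L\'evy's conditional Borel--Cantelli lemma; see \cite[Corollary 2.3]{HH}. For (2), let $\lambda:=m/\mu$ and apply the maximal inequality to the non-negative supermartingale
$\prod_{k\le n}\lambda^{1_{E_k}}\exp(-\lambda\P(E_k|\cH_{k-1}))$.
\eop

\section{Proof of Theorem \ref{inner}}

\subsection{General theory}\label{s41}

For given $n$, the \emph{depth} of a site $z$ is $r_n-|z|$.

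\begin{lemma}\label{holes}
Let $n$ be large and $1\le h\le h'\le r_n^{1/3}$.

$(1)$ If $z$ has depth $h$, then $\P(z\notin A(n))\le\exp(-dh^2/g+Ch)$.

$(2)$ If $Z$ consists of $k$ sites with depths in $[h,h']$ and mutual distances at least $k$, then
\[
\P(Z\cap A(n)=\emptyset)\le\exp(-ckh^2+Ck^2h').
\]
\end{lemma}
\pf Write $r=r_n$ and $\psi:=\theta\sum_{z\in Z}G_r(\cdot,z)$. In case (1), take $Z=\{z\}$ and $\theta=1/g$. Then $\psi\le1$, and $\psi\le1-1/g$ off $Z$. In case (2), any site is at distance less than $k/2$ from at most one point of $Z$, so $\sum_{z\in Z}G(x-z)\lesssim1$. We may therefore take a constant $\theta>0$ for which $\psi\le1/2$.

Let $X'_j:=S^j_{\sigma_j\wedge\tau_r}$. The function $\psi$ is harmonic on $B_r\setminus Z$. Hence $\E[\psi(X'_j)|\F_{j-1}]=\psi(0)$ on $\{Z\cap A(j-1)=\emptyset\}$, and
\[
M_j:=1_{\{Z\cap A(j)=\emptyset\}}\prod_{i\le j}\frac{1-\psi(X_i')}{1-\psi(0)}
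\]
is a non-negative supermartingale with $M_0=1$. Those $X_i'$, $i\le n$, which lie in $B_r$ are distinct sites of $A(n)$, and $\psi$ vanishes at the others. So on $\{Z\cap A(n)=\emptyset\}$,
\[
M_n\ge e^{n\psi(0)}\prod_{x\in B_r\setminus Z}(1-\psi(x))\ge\exp\Big(n\psi(0)-\sum\psi-C\sum\psi^2\Big).
\]
Since $n=\omega_dr^d$ and $\E M_n\le1$, we get
\[
\P(Z\cap A(n)=\emptyset)\le\exp\Big(-\theta\sum_{z\in Z}u_r(z)+C\sum\psi^2\Big).
\]
If $z$ has depth $t\ge1$, then \eqref{green} and Lemma \ref{rw}(1) give
\[
\sum_xG_r(x,z)^2\lesssim\sum_{|x-z|\le t}(1+|x-z|)^{4-2d}+t^2\sum_{|x-z|>t}|x-z|^{2-2d}\lesssim t .
\]
Both assertions now follow from Lemma \ref{rw}(2) and the Cauchy--Schwarz inequality.
\eop

From now on $R$ is a large power of $2$. Fix $K>\max\{\beta_d,\sqrt g\}$ and put
\[
\ell:=K\sqrt{\log R},\qquad \eta:=\frac1{14d},\qquad s:=\ell^{1-\eta},\qquad \A_R:=\{z\in\Z^d:3R/4\le|z|\le5R/2\}.
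\]
Let $\Omega_R$ be the event that $B_{r_n-\ell}\subset A(n)\subset B_{r_n+\ell}$ whenever $r_n\le4R$. By Theorem \ref{known}, almost surely $\Omega_R$ holds for all large $R$.

An event is called \emph{negligible} if its probability is $O(R^{-\gamma})$ for every $\gamma$, uniformly in the sites and times on which it depends. A union of polynomially many negligible events is negligible.

The points $r_k$ have density $d\omega_dr^{d-1}$ near $r$. Hence Lemma \ref{rw}(2) gives, for $R/2\le|x|\le3R$, $0\le b\le\ell$ and $0\le H\le2\ell$,
\begin{equation}\label{sumG}
\sum_{k:\ r_k+b\le|x|+H}G_{r_k+b}(0,x)=\int_0^H2d\,t\,\mathrm dt+O(\ell)=dH^2+O(\ell).
\end{equation}

\begin{prop}\label{sparse}
Let $\Omega_R'$ be the event that $\Omega_R$ holds and
\[
\big|(A(n)\setminus B_{r_n})\cap B(x,\ell)\big|\le\ell^{d-1/7}\qquad\mbox{whenever }x\in\Z^d\mbox{ and }R/2\le r_n\le3R.
\]
Then $\Omega_R\setminus\Omega'_R$ is negligible.
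\end{prop}
\pf Fix $n$ and write $r=r_n$. It is enough to treat a fixed $x$ with $r-\ell\le|x|\le r+2\ell$, since for other $x$ the set is empty on $\Omega_R$.

\emph{Step 1: a test function.} Choose a site $y$ with $r+3\ell\le|y|\le r+4\ell$ and $|y-x|\le5\ell$. Put $\rho:=r+C_0\ell$ and $f:=\ell^{d-2}G_\rho(\cdot,y)$. We have $G_\rho(w,y)=G(w-y)-\E_wG(S_{\tau_\rho}-y)$. By \eqref{green} we can therefore fix $C_0>4$ so large that
\begin{equation}\label{flow}
f\ge c\quad\mbox{on }B(x,\ell).
\end{equation}
For $w\in B_{r+\ell}$, Lemma \ref{rw}(1) gives
\begin{equation}\label{fup}
f(w)\lesssim(\ell/|w-y|)^{d-1}\lesssim1,\qquad\mbox{and}\qquad f(w)\lesssim(\ell/|w-y|)^{d}\quad\mbox{if }|w|\ge r-\ell .
\end{equation}
So $\sum_{B_{r+\ell}}f^2\lesssim\ell^d$. By \eqref{shell}, the sum of $f$ over any shell of width one in $\{r-\ell\le|w|<r+\ell\}$ is $O(\ell^{d-1})$.

\emph{Step 2: the excess is bounded by the deficit.} Let $\theta:=\ell^{-1/3}$. Since $f$ is superharmonic on $B_\rho$, the product
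$\prod_{k\le n}(1+\theta f(S^k_{\sigma_k\wedge\tau_\rho}))/(1+\theta f(0))$ has mean at most one. Outside a negligible event it is therefore at most $\exp(\ell^{7/3})$. On $\Omega_R$ we have $\sigma_k<\tau_\rho$ for $k\le n$. Using $t-t^2\le\log(1+t)\le t$ for $t\ge0$, we obtain
\[
\sum_{A(n)}f\le nf(0)+\theta\sum_{A(n)}f^2+\ell^{8/3}\le nf(0)+C\ell^{d-1/3}.
\]
By Lemma \ref{rw}(3), $nf(0)=\sum_{B_r}f+O(\ell^{d-1})$. Thus
\begin{equation}\label{balance}
\sum_{A(n)\setminus B_r}f\le\sum_{B_r\setminus A(n)}f+C\ell^{d-1/3}.
\end{equation}

\emph{Step 3: the deficit.} On $\Omega_R$, all sites of $B_r\setminus A(n)$ have depth at most $\ell$. Those of depth less than $\ell^{5/6}$ contribute $O(\ell^{d-1/6})$ to the right side of \eqref{balance}. Those outside $B(y,\ell^2)$ contribute $O(\ell^{d-1})$, by \eqref{shell} and \eqref{fup}.

Let $k:=\lceil\ell^{1/2}\rceil$. By Lemma \ref{holes}(2), the remaining vacant sites include $k$ points at mutual distances at least $k$ with probability at most
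\[
(C\ell^{2d})^k\exp(-c\ell^{13/6}+C\ell^2).
\]
This event is negligible. Outside it, the remaining vacant sites are covered by fewer than $k$ balls of radius $k$. They then contribute $O(\ell^{(d+1)/2})=O(\ell^{d-1})$. So the left side of \eqref{balance} is $O(\ell^{d-1/6})$, and \eqref{flow} finishes the proof.
\eop

If $|x|\ge r_n+s$, then $B(x,s)\subset B(x,\ell)\setminus B_{r_n}$. Lemma \ref{cross} with $L=s$ and $v^{1/d}=\ell^{1-2\eta}$ gives the following statement, in which $A(n)$ is regarded as a fixed set.

\begin{cor}\label{trap}
Suppose that $\Omega_R'$ holds, $R/2\le r_n\le3R$ and $|x|\ge r_n+s$. Then a walk from $x$ stays in $A(n)$ at all times before its exit from $B(x,s)$ with probability at most $p:=2\exp(-c\ell^\eta)$.
\end{cor}

\subsection{Deep holes}\label{s42}

The next result shows that the rate $d/g$ in Lemma \ref{holes}(1) is sharp.

\begin{prop}\label{deep}
Fix $0<a\le K$ and $\nu>da^2/g$. Put $h:=a\sqrt{\log R}$ and $n_z:=\max\{n:r_n\le|z|+h\}$. Uniformly over deterministic sets $Z\subset\A_R$ with $|Z|\ge R^\nu$, the event
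\[
\Omega_R\cap\{z\in A(n_z)\mbox{ for all }z\in Z\}
\]
is negligible.
\end{prop}

\pfof{Theorem \ref{inner}} Let $h=a\sqrt{\log R}$. For $z\in\A_R$, let $n'_z$ be the least $n$ with $r_n\ge|z|+h$. By Lemma \ref{holes}(1),
\[
\P(z\notin A(n_z'))\le R^{-da^2/g+o(1)}.
\]
Suppose that $R\le r_n<2R$, that $\Omega_R$ holds and that $\delta_I(n)\ge h$. Then $z\notin A(n'_z)$ for some $z$ with $r_n-\ell\le|z|\le r_n$. For a given $n$ there are $R^{d-1+o(1)}$ such sites. Hence $\P(\delta_I(n)\ge h)\to0$ if $a^2>(d-1)g/d$. For all these $n$ together there are $O(R^d)$ such sites. If $a^2>g$, the resulting bound is summable over dyadic $R$. So the upper limit is almost surely at most $\sqrt g$.

Now let $a^2<(d-1)g/d$ and $R\le r_n<2R$. Apply Proposition \ref{deep} to $Z=\{z:r_n-h\le|z|<r_n-h+d\}$. This set has at least $cR^{d-1}$ sites, and $n\le n_z$ for each of them. Hence $\Omega_R\cap\{\delta_I(n)<h-d\}$ is negligible. Summing over $n$ and $R$ shows that the lower limit is almost surely at least $\sqrt{(d-1)g/d}$. Together with the first paragraph, this proves convergence in probability. Passing to an almost surely convergent subsequence then identifies the lower limit.

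Finally, let $a^2<g$ and apply Proposition \ref{deep} to $Z=\A_R$. Almost surely, for every large $R$ there is $z\in\A_R$ with $z\notin A(n_z)$, and then $\delta_I(n_z)\ge h-1$. So the upper limit is at least $\sqrt g$.
\eop

\pfof{Proposition \ref{deep}} By passing to a subset and decreasing $\nu$ slightly, we may assume that the points of $Z$ have mutual distances at least $\ell^7$. Only indices $k$ with $r_k\le3R$ are considered. Note that $h\le\ell$.

\emph{Step 1: an independent model.} Let $Z_k:=\{z\in Z:k\le n_z\}$. Let $\zeta_k$ be the first time at which $S^k$ visits $Z_k$ or leaves
\[
B_{r_k+2s}\cup\bigcup_{z\in Z}B(z,2s).
\]
Put $Y_k:=S^k_{\zeta_k}$. The stopped paths $S^k[0,\zeta_k]$ are independent; let $\cG$ be the $\sigma$-field they generate. The balls $B(z,2s)$ are far apart, so the $k$-th stopped path lies in $B_{\rho_k}$, where $\rho_k:=r_k+7s$. Moreover $|Y_k|\ge r_k-h$.

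Call $z\in Z$ \emph{free} if $Y_k\ne z$ for all $k\le n_z$. In that case none of the first $n_z$ stopped paths visits $z$. For $z\in B_{\rho_k}$ we have $G_{\rho_k}(z,z)\ge\max\{1,\,g-C(1+\rho_k-|z|)^{2-d}\}$. Therefore
\[
\P(Y_k=z)\le\frac{G_{\rho_k}(0,z)}{G_{\rho_k}(z,z)}\le\Big(\frac1g+\frac{C}{1+\rho_k-|z|}\Big)G_{\rho_k}(0,z).
\]
By Lemma \ref{rw}(2) and \eqref{sumG}, these probabilities are uniformly $o(1)$ for $k\le n_z$, and their sum is at most $d(h+7s)^2/g+O(\ell)$. Hence
\begin{equation}\label{free}
\P(z\mbox{ is free})\ge R^{-da^2/g-o(1)}.
\end{equation}

Regard $k$ as a ball which falls in the bin $Y_k$ if $Y_k\in Z_k$, and in an extra bin otherwise. For independent balls with arbitrary distributions, the occupancy numbers are negatively associated \cite{DR}. So the probability that a given subset of $Z$ has no free site is at most the product of the corresponding one-site probabilities. Divide $Z$ into $m:=\lceil\ell^2\rceil$ parts of nearly equal size. By \eqref{free} and $\nu>da^2/g$, outside a negligible event each part contains a free site.

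By \eqref{sumG}, $\sum_k\P(Y_k=y)\lesssim\ell^2$ for $R/2\le|y|\le3R$. By Lemma \ref{bc}(2), outside a negligible event each such $y$ equals $Y_k$ for at most $\ell^3$ indices $k$.

Let $\Gamma\in\cG$ be the event that the conclusions of the last two paragraphs hold. On $\Gamma$, choose distinct free sites $z_1,\dots,z_m$ in a $\cG$-measurable way.

\emph{Step 2: the free sites are not all filled.} Put $\cH_k:=\cG\vee\F_k$. Given $\cH_{k-1}$, the part of $S^k$ after $\zeta_k$ is a simple random walk from $Y_k$. Let $z$ be one of the $z_i$ and let $k\le n_z$. If $X_k=z$, then this walk from $Y_k$ stays in $A(k-1)$ until it visits $z$. We bound the conditional probability of this on $\Gamma\cap\Omega_R'$.

It is zero unless $|z|<r_k+\ell+1$, and in that case $||Y_k|-|z||\le3\ell$. Since $A(k-1)\subset B_{|z|+4\ell}$, Lemma \ref{rw}(1) shows that a walk from $w\ne z$ with $|w|\ge|z|-4\ell$ stays in $A(k-1)$ until it visits $z$ with probability $O(\ell^2|w-z|^{-d})$.

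If $Y_k\in Z_k$, we use this bound with $w=Y_k$, and note that $|Y_k-z|\ge\ell^7$. Otherwise $|Y_k|\ge r_k+2s$ and $|Y_k-z|\ge2s$. The walk must then first cross $B(Y_k,s)$ inside $A(k-1)$, and it leaves this ball at distance at least $|Y_k-z|/3$ from $z$. By Corollary \ref{trap}, in both cases
\[
\P(X_k=z|\cH_{k-1})\lesssim\ell^2|Y_k-z|^{-d}\big(p+1_{\{|Y_k-z|\ge\ell^7\}}\big)1_{\{||Y_k|-|z||\le3\ell\}}.
\]
Each value of $Y_k$ occurs at most $\ell^3$ times. Summing over $O(\ell)$ shells by \eqref{shell}, we get
\[
\sum_{k\le n_z}\P(X_k=z|\cH_{k-1})\lesssim\ell^6(p+\ell^{-7})\lesssim\ell^{-1}.
\]
Let $E_k:=\Gamma\cap\{X_k=z_i\mbox{ and }k\le n_{z_i}\mbox{ for some }i\}$. On $\Gamma\cap\Omega_R'$, the sum of the conditional probabilities of these events is at most $Cm/\ell$. If also $z_i\in A(n_{z_i})$ for all $i$, then $m$ of them occur. By Lemma \ref{bc}(2), this has probability at most $(Ce/\ell)^m$, which is $O(R^{-\gamma})$ for every $\gamma$. Since $\Gamma^c$ and $\Omega_R\setminus\Omega_R'$ are negligible, the proposition follows.
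\eop

\section{Proof of Theorem \ref{outer}}\label{s5}

\subsection{Proof of Theorem \ref{outer} and Corollary \ref{asym}}

We deduce the theorem from three propositions, which are proved in the remaining subsections. The first is deterministic.

\begin{prop}\label{var}
The limit $\kappa=\lim_{h\to\infty}h^{-2}\cE_*(h)$ exists and lies in $[0,\frac12\operatorname{arccosh}d]$. For every $\varepsilon>0$ there are $y\in\Z^d\setminus\{0\}$ and connected sets $T_N\supset\{0,Ny\}$, $N\ge1$, such that
\begin{equation}\label{thin}
\sup_N\frac{|T_N|}N<\infty,\qquad\limsup_{N\to\infty}\frac{\cE(T_N)}{N^2|y|^2}\le\kappa+\varepsilon.
\end{equation}
\end{prop}

\begin{prop}\label{up}
There are events $\Omega''_R\subset\Omega_R$, with $\Omega_R\setminus\Omega_R''$ negligible, which have the following property. Fix $a>0$ and put $h:=a\sqrt{\log R}$. Uniformly in $z\in\A_R$, with $n:=\max\{k:r_k\le|z|-h\}$,
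\[
\P\big(\{z\in A(n)\}\cap\Omega_R''\big)\le R^{-\kappa a^2+o(1)}.
\]
\end{prop}

\begin{prop}\label{low}
Fix $a>0$ and $\varepsilon\in(0,1/3)$. Let $n$ be large, $r:=r_n$ and $h:=a\sqrt{\log r}$. There is an event $\Gamma_n$ with $\P(\Gamma_n^c)\le e^{-cr}$ such that, for $1\le n_0<n$, on $\{A(n_0)\subset B_{r-h}\}$,
\[
\P\big(\delta_O(n)\ge(1-3\varepsilon)h\,\big|\,\F_{n_0}\big)\ge\Big(1-\exp\big(-r^{d-1-(\kappa+2\varepsilon)a^2}\big)\Big)\P(\Gamma_n|\F_{n_0}).
\]
\end{prop}

\pfof{Theorem \ref{outer}} Suppose that $(\kappa+2\varepsilon)a^2<d-1$. By Proposition \ref{low} with $n_0=1$, the probabilities of the events $\{\delta_O(n)<(1-3\varepsilon)a\sqrt{\log r_n}\}$ are summable. If $\kappa$ were zero, $a$ could be taken arbitrarily large, contrary to Theorem \ref{known}. So $\kappa>0$, and the lower limit is almost surely at least $\sqrt{(d-1)/\kappa}$.

Next suppose that $(\kappa+2\varepsilon)a^2<d$. Put $n_j:=\lfloor\omega_d(j\log j)^d\rfloor$ and
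\[
E_j:=\big\{\delta_O(n_j)\ge(1-3\varepsilon)a\sqrt{\log r_{n_j}}\big\}\in\F_{n_j}.
\]
We have $r_{n_j}-r_{n_{j-1}}\sim\log j$. By Theorem \ref{known}, almost surely Proposition \ref{low} applies to the pair of times $n_{j-1},n_j$ for all large $j$. The series $\sum_j\P(\Gamma_{n_j}^c|\F_{n_{j-1}})$ has finite mean, so its terms tend to zero almost surely. Hence, almost surely, for large $j$,
\[
\P(E_j|\F_{n_{j-1}})\ge c\min\big\{1,\ (j\log j)^{d-1-(\kappa+2\varepsilon)a^2}\big\}.
\]
The sum of the right side diverges. By Lemma \ref{bc}(1), infinitely many $E_j$ occur. So the upper limit is at least $\sqrt{d/\kappa}$.

For the upper bounds, let $R\le r_n<2R$. If $\Omega_R''$ holds and $\delta_O(n)\ge a\sqrt{\log R}$, then the event in Proposition \ref{up} occurs for some $z$ with $r_n\le|z|\le r_n+\ell$. There are $R^{d-1+o(1)}$ such sites for a given $n$, and $O(R^d)$ in all. The first count gives $\P(\delta_O(n)\ge a\sqrt{\log R})\to0$ when $\kappa a^2>d-1$. This proves convergence in probability and identifies the lower limit. The second count gives a bound which is summable over dyadic $R$ when $\kappa a^2>d$. This identifies the upper limit.
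\eop

\pfof{Corollary \ref{asym}} Each error increases by at most one in a single step. So the upward steps of the normalized errors tend to zero, which proves (1).

For (2), recall that $g=\E(1-d^{-1}\sum_{i\le d}\cos\Theta_i)^{-1}$, with $\Theta_i$ independent and uniform on $[0,2\pi]$. Write the mean of the $d$ cosines as the average of the means over all triples. Jensen's inequality then shows that $g$ is at most its value for $d=3$, which is $1.516\ldots$ by \cite{Wa}. Hence
\[
\frac{d-1}\kappa\ge\frac{2(d-1)}{\log(2d)}>2>g .
\]
So the lower limit in Theorem \ref{outer} exceeds the upper limit in Theorem \ref{inner}.
\eop

\subsection{Proof of Proposition \ref{var}}

By the strong Markov property, $D_T(x,z)\le D_T(x,w)+D_T(w,z)$. Moreover $D_T$ decreases when $T$ is enlarged, and $D_T(x,w)\le\log(2d)$ for neighbours $x,w\in T$.

We need the energy of a set with several roots. For finite connected $T$ and $\emptyset\ne\Sigma\subset T$, put
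\[
V(x):=\min_{w\in\Sigma}D_T(w,x),\qquad\cE(T,\Sigma):=\sum_{x\in T}V(x).
\]
Then
\begin{equation}\label{lip}
V(x')\le V(x)+D_T(x,x'),\qquad x,x'\in T .
\end{equation}
The next lemma stretches a tentacle by a factor $N$. The tentacle is cut along level sets of $V$, and each piece is repeated $N$ times.

\begin{lemma}\label{replicate}
Let $T,\Sigma$ be as above, and let $z\in T$ be at Euclidean distance at least $h>0$ from $\Sigma$. Put $\lambda:=\log(2d|T|)$ and let $b\ge\lambda$. Then there are $y\in\Z^d$ with $|y|\ge h$ and connected sets $T_N\supset\{0,Ny\}$ such that $\sup_N|T_N|/N<\infty$ and
\[
\limsup_{N\to\infty}N^{-2}\cE(T_N)\le(1+5\lambda/b)^2\big(\cE(T,\Sigma)+5b|T|\big).
\]
\end{lemma}
\pf \emph{Step 1: cutting points.} Fix $U\in[0,b)$ and put $t_j:=jb-U$ for $j\in\Z$. Since $V(z)>0$, there is $J\ge1$ with $t_{J-1}<V(z)\le t_J$. We choose sites $x_J:=z,\ x_{J-1},\dots,x_0$ in this order.

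Suppose that $j\ge1$ and that $x_{j+1}$ has been chosen with $V(x_{j+1})\ge t_j$. Take $w\in\Sigma$ with $D_T(w,x_{j+1})=V(x_{j+1})$. By \eqref{lip}, every path in $T$ from $w$ to $x_{j+1}$ meets $L_j:=\{x\in T:t_j\le V(x)\le t_j+\lambda\}$. Hence
\[
e^{-V(x_{j+1})}\le\sum_{x\in L_j}F_T(w,x)F_T(x,x_{j+1})\le|T|\max_{x\in L_j}e^{-V(x)-D_T(x,x_{j+1})}.
\]
Let $x_j\in L_j$ attain the maximum. Finally take $x_0\in\Sigma$ with $D_T(x_0,x_1)=V(x_1)$. For $0\le j<J$ we then have
\begin{equation}\label{cuts}
V(x_j)\ge t_j,\quad V(x_{j+1})\le t_{j+1}+\lambda,\quad D_T(x_j,x_{j+1})\le V(x_{j+1})-V(x_j)+\log|T|.
\end{equation}

\emph{Step 2: pieces.} For $0\le j<J$, consider the set of $x\in T$ such that
\begin{equation}\label{piece}
D_T(x_j,x)+D_T(x,x_{j+1})\le D_T(x_j,x_{j+1})+\log(2|T|),
\end{equation}
and let $P_j$ be the connected component of $x_j$ in this set. If $x$ violates \eqref{piece}, then a walk from $x_j$ visits $x$ and afterwards $x_{j+1}$, without leaving $T$, with probability at most $F_T(x_j,x_{j+1})/(2|T|)$. Summing over such $x$, we find that $x_{j+1}\in P_j$ and $F_{P_j}(x_j,x_{j+1})\ge F_T(x_j,x_{j+1})/2$. So
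\begin{equation}\label{piececost}
D_{P_j}(x_j,x_{j+1})\le V(x_{j+1})-V(x_j)+\lambda .
\end{equation}
For $x\in P_j$, each term on the left of \eqref{piece} is at most $V(x_{j+1})-V(x_j)+2\lambda$. By \eqref{lip}, this gives $V(x_j)-2\lambda\le V(x)\le V(x_{j+1})+2\lambda$. Hence, by \eqref{cuts},
\begin{equation}\label{levels}
t_j-2\lambda\le V(x)\le t_j+b+3\lambda,\qquad x\in P_j .
\end{equation}
For $x\in T$, let $\mu_U(x)$ be the number of $j\in\Z$ for which the inequalities in \eqref{levels} hold. Then $x$ belongs to at most $\mu_U(x)$ pieces. The average of $\mu_U(x)$ over $U\in[0,b)$ is $1+5\lambda/b$.

\emph{Step 3: replication.} Call $x_j$ the start and $x_{j+1}$ the end of $P_j$. Take $N$ translates of $P_0$, then $N$ translates of $P_1$, and so on. Place the first start at the origin and each later start at the preceding end. The translates may overlap. Their union $T_N$ is connected, has at most $NJ|T|$ sites, and contains $Ny$, where $y:=z-x_0$.

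Let $x'$ be a copy of $x\in P_j$ in one of the translates of $P_j$. The start of that translate is joined to $x'$ by a path in $T_N$ of at most $|T|$ steps. So \eqref{piececost} and the triangle inequality give
\[
D_{T_N}(0,x')\le N\big(V(x_{j+1})+(j+1)\lambda\big)+|T|\log(2d).
\]
By \eqref{cuts} and \eqref{levels},
\[
V(x_{j+1})+(j+1)\lambda\le(1+\lambda/b)(j+2)b\le(1+\lambda/b)(V(x)+5b).
\]
Summing over all copies, we obtain
\[
\limsup_{N\to\infty}N^{-2}\cE(T_N)\le(1+\lambda/b)\sum_{x\in T}\mu_U(x)(V(x)+5b).
\]
Choose $U$ so that the last sum is at most its average over $[0,b)$.
\eop

\pfof{Proposition \ref{var}} Define $\kappa$ for the moment as $\limsup_{h\to\infty}h^{-2}\cE_*(h)$. Let $e_1$ be a coordinate vector and $\gamma:=\operatorname{arccosh}d$. For a segment $T=\{0,e_1,\dots,Ne_1\}$, solving the difference equation gives $F_T(0,je_1)=\sinh\gamma/\sinh((j+1)\gamma)$. Thus $\cE(T)=\gamma N^2/2+O(N)$ and $\kappa\le\gamma/2$.

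The function $\cE_*$ is non-decreasing, and the sets of Lemma \ref{replicate} satisfy $\cE_*(Nh)\le\cE(T_N)$. Hence, under the assumptions of that lemma,
\begin{equation}\label{key}
\kappa h^2\le(1+5\lambda/b)^2\big(\cE(T,\Sigma)+5b|T|\big).
\end{equation}

Now let $h$ be large. Choose a finite connected $W\ni0$ with $\cE(W)\le\cE_*(h)+1\lesssim h^2$, and $z\in W$ with $|z|\ge h$. Since $F_W(0,x)\le1-1/g$ for $x\ne0$, we have $|W|\lesssim h^2$. Let $T$ be the component of $z$ in $W\setminus B_{h^{5/6}}$ and put $\Sigma:=T\cap\partial B_{h^{5/6}}$. By Lemma \ref{cross}, $D_W(0,x)\ge ch^{1/6}$ for $x\in T$. Therefore $|T|\lesssim h^{11/6}$.

After its last visit to $B_{h^{5/6}}$, a path in $W$ from $0$ to $x\in T$ steps into $\Sigma$ and stays in $T$. So
\[
F_W(0,x)\le\sum_{w\in\Sigma}G(w)F_T(w,x)\le g|T|e^{-V(x)}.
\]
It follows that $\cE(T,\Sigma)\le\cE(W)+|T|\log(g|T|)\le\cE_*(h)+o(h^2)$.

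The distance from $z$ to $\Sigma$ is at least $h-h^{5/6}-1$. Using \eqref{key} with $b=\log^2h$, we get $\kappa\le\liminf_{h\to\infty}h^{-2}\cE_*(h)$. So the limit exists. Finally, Lemma \ref{replicate}, applied to this pair $T,\Sigma$ for one sufficiently large $h$, gives \eqref{thin}.
\eop

\subsection{Proof of Propositions \ref{up} and \ref{low}}

\pfof{Proposition \ref{up}} \emph{Step 1: tentacles have few sites.} Call the site $X_k$ \emph{early} if $|X_k|\ge r_k+2s$. Put $m:=\lceil\ell^{2-\eta/2}\rceil$. Let $\Omega_R''$ be the event that $\Omega'_R$ holds and that, for each $z\in\A_R$, the ball $B(z,\ell^2)$ contains fewer than $m$ early sites.

Fix $z\in\A_R$, $x\in B(z,\ell^2)$ and $k$ with $|x|\ge r_k+2s$. Write $G_{A(k-1)}$ for the Green function of the walk killed on leaving $A(k-1)$. By its symmetry,
\[
\P(X_k=x|\F_{k-1})=\frac1{2d}\sum_{x':\,|x'-x|=1}G_{A(k-1)}(x',0).
\]
On $\Omega_R'$ this vanishes unless $|x|<r_k+\ell+1$, which leaves $O(\ell R^{d-1})$ values of $k$. For these, stop the walk from $x'$ on leaving $B(x',s)$. By Corollary \ref{trap} and Lemma \ref{rw}(2),
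\[
G_{A(k-1)}(x',0)\le p\max_{|w|\ge r_k}G_{r_k+\ell}(w,0)\lesssim p\,\ell R^{1-d}.
\]
So, on $\Omega'_R$, the conditional probabilities of the events $\{X_k\in B(z,\ell^2),\ X_k\mbox{ is early}\}$ have sum at most $Cp\,\ell^{2d+2}\le\exp(-c\ell^\eta)$. By Lemma \ref{bc}(2), the probability that $\Omega_R'$ holds and $m$ of these events occur is at most $\exp(-c\ell^{2+\eta/2})$. Hence $\Omega_R\setminus\Omega_R''$ is negligible.

\emph{Step 2: the cost of a given tentacle.} Suppose that $\Omega''_R$ holds and $z\in A(n)$. Put $\rho:=r_n+2s$ and consider the component of $z$ in $A(n)\setminus B_\rho$. All its sites are early. It has fewer than $m$ sites, since otherwise $m$ of them would lie in $B(z,\ell^2)$. There are at most $C^m$ connected sets of this size containing $z$. Fix a possible value $T$ of the component and put $\Sigma:=T\cap\partial B_\rho$. This set is non-empty because $A(n)$ is connected.

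For $x\in T$ and $k\le n$, let $E_{k,x}$ be the event that $S^k$ is in $\Sigma$ at some time before $\tau_{r_k+\ell}$, and from there reaches $x$ without leaving $T$. This event depends only on $S^k$. Since $|w|\ge r_n$ on $\Sigma$, \eqref{sumG} gives
\[
\sum_{k\le n}\P(E_{k,x})\le\sum_{w\in\Sigma}\sum_{k\le n}G_{r_k+\ell}(0,w)F_T(w,x)\le C\ell^2m\,e^{-V(x)}.
\]
Suppose that $\Omega_R$ holds, the component is $T$ and $x=X_k\in T$. By considering the last visit of $S^k$ to $B_\rho$ before $\sigma_k$, we see that $E_{k,x}$ occurs. Different sites $x$ correspond to different indices $k$, and the walks are independent. Therefore
\[
\P\big(\Omega_R,\mbox{ the component is }T\big)\le\prod_{x\in T}\sum_{k\le n}\P(E_{k,x})\le(C\ell^2m)^m e^{-\cE(T,\Sigma)}.
\]
The distance from $z$ to $\Sigma$ is at least $h-2s-1$. So \eqref{key} with $b=\log^2\ell$ gives $\cE(T,\Sigma)\ge\kappa h^2-o(\ell^2)$, uniformly in $T$. Since $m\log\ell=o(\ell^2)$, summing over $T$ proves the proposition.
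\eop

\pfof{Proposition \ref{low}} Take $y$ and $T_N$ as in \eqref{thin}, and put $N:=\lceil h/|y|\rceil$. Then $|T_N|\le C_1h$ for a constant $C_1$. Let
\[
\rho:=r-\varepsilon h,\qquad\mathcal C:=\{x\in\partial B_\rho:\ x\cdot y\ge(1-\varepsilon)|x||y|\}.
\]

\emph{Step 1: stopping particles on a sphere.} Using the walks $S^k$, define a second process by $\widehat A(0):=\emptyset$ and the following rule. Let $\widehat X_k$ be the first site outside $\widehat A(k-1)$ visited by $S^k$. If $\widehat X_k\in B_\rho$, add it to the cluster. Otherwise leave the cluster unchanged, and say that particle $k$ is stopped at $\widehat X_k\in\partial B_\rho$.

Let $f(x):=\P_x(S_{\tau_\rho}\in\mathcal C)$. By Donsker's theorem, $f(0)\ge c$. The sums $\sum_{k\le j}(f(\widehat X_k)-f(0))$ form a martingale with increments bounded by one. Let $\Gamma_n$ be the event that its value at $j=n$ is at least $-r^{d-1}$. By Azuma's inequality, $\P(\Gamma_n^c)\le\exp(-cr^{d-2})\le e^{-cr}$. On $\Gamma_n$, by Lemma \ref{rw}(3), the number of particles stopped in $\mathcal C$ is at least
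\begin{equation}\label{stopped}
\sum_{k\le n}f(\widehat X_k)-\sum_{B_\rho}f\ge(n-\omega_d\rho^d)f(0)-Cr^{d-1}\ge c_1hr^{d-1}
\end{equation}
for a constant $c_1>0$.

\emph{Step 2: groups.} Let $M$ be an integer, $Q:=\{0,\dots,M-1\}^d$, $\widetilde T:=T_N\cup Q$ and $m:=|\widetilde T|$. For fixed $M$ and large $n$ we have $m\le2C_1h$. At most $C(r/M)^{d-1}$ of the cubes $x+Q$, $x\in M\Z^d$, meet $\partial B_\rho$, where $C$ does not depend on $M$.

In each cube, divide the particles stopped in $\mathcal C$ into groups of $m$, leaving fewer than $m$ over. Fix $M$ so large that at most $c_1hr^{d-1}/2$ particles are left over in total. By \eqref{stopped}, on $\Gamma_n$ there are at least $cr^{d-1}$ groups.

Any two sites of $Q$ are joined within $Q$ by a path of at most $dM$ steps. By Lemma \ref{abel}(2), a group in $x+Q$, in the absence of all other particles, therefore has stabilization $x+\widetilde T$ with probability at least
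\begin{equation}\label{success}
\exp\big(-\cE(T_N)-2dMm\log(2d)\big)\ge r^{-(\kappa+\varepsilon)a^2-o(1)}.
\end{equation}
In this case we call the group successful. The cube $x+Q$ contains a site of $\mathcal C$, so a successful group occupies the site $x+Ny$, for which
\[
|x+Ny|\ge\rho+(1-\varepsilon)h-dM\ge r+(1-3\varepsilon)h .
\]

\emph{Step 3: releasing the groups.} Condition on $\F_{n_0}$ and suppose that $A(n_0)\subset B_{r-h}$. Then $\widehat A(n_0)=A(n_0)$, and none of the first $n_0$ particles is stopped. By Lemma \ref{abel}(1), we may sample the conditional law of $A(n)$ by legal moves in the following order.

First move the remaining $n-n_0$ particles as in Step 1. With conditional probability at least $\P(\Gamma_n|\F_{n_0})$, this produces at least $cr^{d-1}$ groups. Next stabilize the groups one after another, each time ignoring all particles outside the group. These moves are also legal for the full configuration. Each group uses fresh instructions, so the outcomes are conditionally independent. Finally complete the stabilization in any order.

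Every site occupied by a successful group belongs to the final cluster. By \eqref{success}, if there are at least $cr^{d-1}$ groups, then the probability that none succeeds is at most $\exp(-r^{d-1-(\kappa+2\varepsilon)a^2})$ for large $n$. This is the asserted bound.
\eop

\end{document}
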